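# Convergent Birkhoff normal forms without analytic integrability

Claude

*Autonomous unpublished manuscript*

*Abstract.* We show that a convergent and non-degenerate Birkhoff normal form does not force a real analytic system to be analytically integrable, even when the frequency is Diophantine. Every non-linear convergent series with irrational frequency is the normal form, at an elliptic fixed point, of an analytic area preserving map with no non-constant analytic first integral. In three or more degrees of freedom there are Lyapunov unstable invariant tori whose normal form is a non-degenerate quadratic polynomial. This answers a question of Krikorian in the negative.

*Résumé.* Nous montrons qu'un système analytique réel peut avoir une forme normale de Birkhoff convergente et non dégénérée sans être analytiquement intégrable, même si la fréquence est diophantienne. Nous traitons les points fixes elliptiques en dimension deux et les tores invariants à partir de trois degrés de liberté.

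*Key words:* Birkhoff normal form, logarithmic derivative, integrability, resonance. *MSC2020:* 37J40, 37J30, 37J25, 70K45.

## 0. Introduction.

This paper starts from the work [IaSj] of Iantchenko and Sjöstrand, where logarithms and Birkhoff normal forms of canonical transformations and of their quantizations are constructed to infinite order at a fixed point. Convergence is not studied there. For an analytic system two series are involved, the normal form and the transformation which leads to it, and we ask whether convergence of the first implies convergence of the second.

The transformation is generically divergent by a theorem of Siegel [Si]. It can be chosen convergent if there are enough analytic first integrals (Ito [It], Zung [Zu]). Generic divergence of the normal form itself was proved by Krikorian [Kr], who decided an alternative due to Pérez-Marco [Pe]. On the other hand, Bruno [Br] and Rüssmann [Rü1,2] showed that under an arithmetic condition, a normal form which is linear in the actions is always reached by a convergent transformation.

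Krikorian therefore asked ([Kr], Question 3 in the arXiv version) whether a real analytic symplectic map or Hamiltonian is analytically integrable near a Diophantine elliptic fixed point or invariant torus, when its normal form is convergent and non-degenerate. He singled out area preserving maps, for which he proved that convergence makes the complement of the invariant circles abnormally small. De la Llave and Saprykina [LlSa] obtained a positive result for certain tori of frequency zero. In their section 1.4 they propose that a convergent normal form at a torus can be reached by a convergent transformation whenever its frequency map is a local diffeomorphism. The closest negative result known to us is that of Farré and Fayad [FaFa]. They construct unstable analytic tori with convergent normal forms, but these normal forms have degenerate frequency maps.

The idea that we take from [IaSj] is to place the object under study in a family and to work with the logarithmic derivative of the family. A non-linear problem then becomes a linear one, whose solvability is decided by averages along a Hamilton flow. We use this twice. First we find perturbations which can be conjugated away on a complex ring surrounding a resonant hypersurface, but not on the hypersurface itself. Then we split the conjugating map, in order to insert such a perturbation into a given system without changing the normal form. This is repeated for a sequence of resonances.

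Several other ideas are borrowed. The splitting is a Hamiltonian version of a theorem of Forstnerič ([Fo], Theorem 4.1), whose iteration we follow. Successive conjugations go back to Anosov and Katok [AnKa], and Runge's theorem and deformations of complex structures were used in that context by Berger [Be]. The drift along isotropic resonances in section 5 is classical, see [Ne].

Let $F(I)=\omega I+\dots$ be a convergent real power series with $\omega$ irrational and $F''\not\equiv0$, and put
$$\kappa_0=\exp 2\pi H_{F(I)},\qquad I=(x^2+\xi^2)/2.\tag{0.1}$$
Our first result (Theorem 4.2) gives real analytic area preserving maps, arbitrarily close to $\kappa_0$, which have the normal form $F$ at the origin and no non-constant analytic first integral. Their normalizing transformations and formal logarithms all diverge, although the maps are $C^\infty$ conjugate to $\kappa_0$. The choice $F=\omega I+I^2$ with $\omega$ Diophantine answers Krikorian's question. In view of [Rü2], for a Bruno number $\omega$ the linear series is the *only* convergent normal form which forces a convergent normalization. The theorem also covers invariant circles with $F''(0)=0$.

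Our second result (Theorem 5.1) concerns tori in $n\ge3$ degrees of freedom. For every rationally independent $\omega\in\mathbf R^n$ we obtain a real analytic Hamiltonian whose normal form at $I=0$ is exactly
$$\omega\cdot I+\tfrac12QI\cdot I,\qquad \det Q\ne0,\tag{0.2}$$
and for which the torus $I=0$ is Lyapunov unstable. So the statement proposed in [LlSa] fails at Diophantine tori, where there need not even be a topological conjugacy to the normal form.

The construction gives no information about circles with $F''(0)\ne0$, about tori with definite $Q$, or about equilibrium points of autonomous Hamiltonians. We make no claim in those cases.

The sections are arranged as follows.

Section 1 recalls the rules for logarithmic derivatives and contains the splitting result.

Section 2 introduces charts and models, and shows how to insert a resonance.

Section 3 constructs the periodic functions needed at an elliptic fixed point.

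Section 4 treats area preserving maps.

Section 5 treats invariant tori.

## 1. Logarithmic derivatives and splitting.

We work on the flat complex manifold $X=(\mathbf C/2\pi\mathbf Z)^{n'}\times\mathbf C^{n'}\times\mathbf C^{2n''}$, with points $\rho=(\theta,y,x,\xi)$ and symplectic form $\sum dy_j\wedge d\theta_j+\sum d\xi_j\wedge dx_j$. The Hamilton field of $p$ is
$$H_p=p'_y\cdot\partial_\theta-p'_\theta\cdot\partial_y+p'_\xi\cdot\partial_x-p'_x\cdot\partial_\xi .$$
A holomorphic function or map is called *real* if it commutes with complex conjugation. The *symmetrization* of a holomorphic function $f$ is the real function $(f(\rho)+\overline{f(\bar\rho)})/2$. Put
$$\Lambda=\{y=x=\xi=0\},\qquad K_R=\{|\operatorname{Im}\theta|^2+|y|^2+|x|^2+|\xi|^2\le R^2\}.$$
We write $\mathcal O_N$ for a quantity vanishing to order $N$ on $\Lambda$, and $L(r)$ for the open $r$-neighborhood of a set $L$. Note that $K_R(r)$ is the interior of $K_{R+r}$.

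Let $q_s$, $0\le s\le1$, be a continuous family of holomorphic functions. Its *flow* is the family of canonical transformations given by
$$\partial_s\kappa_s=H_{q_s}\circ\kappa_s,\qquad\kappa_0=\mathrm{id},\tag{1.1}$$
and we call $q_s$ the *logarithmic derivative* of $\kappa_s$. (The function used in [IaSj], (1.23), is $q_s\circ\kappa_s$.) If $|H_{q_s}|\le d\le\delta$ on $L(r)$, then $\kappa_s$ and $\kappa_s^{-1}$ are defined on $L(r-\delta)$ and move points by at most $d$. If $q_s=\mathcal O_{N+1}$, then $\kappa_s=\mathrm{id}+\mathcal O_N$.

If $\alpha_s,\beta_s$ have the logarithmic derivatives $a_s,b_s$, then by the chain rule those of $\alpha_s\circ\beta_s$ and $\alpha_s^{-1}$ are
$$a_s+b_s\circ\alpha_s^{-1}\quad\text{and}\quad-a_s\circ\alpha_s.\tag{1.2}$$
For a family of Hamiltonians $p_s$ we have $\partial_s(p_s\circ\kappa_s)=(\partial_sp_s-H_{p_s}q_s)\circ\kappa_s$, so
$$H_{p_s}q_s=\partial_sp_s\quad\Longrightarrow\quad p_s\circ\kappa_s=p_0.\tag{1.3}$$

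Fix $K=K_R$ and an integer $N\ge3$. Let $A,B$ be compact sets, invariant under conjugation, with
$$K=A\cup B,\qquad K\cap\Lambda\subset A,\qquad\operatorname{dist}(A\setminus B,B\setminus A)>0.\tag{1.4}$$
Put $E=A\cap B$, and let $r_*\in\,]0,1]$ be less than a third of the distance in (1.4). If a point of $A$ and a point of $B$ are at distance $<2r_*$, one of them lies in $E$. Hence $A(r)\cap B(r)=E(r)$ for $r\le r_*$.

**Lemma 1.1.** *There is a constant $M$ such that for $0<r\le r_*$, every bounded real holomorphic function $q$ on $E(r)$ can be written $q=a-b$. Here $a,b$ are real and holomorphic on $A(r),B(r)$ and depend linearly on $q$. Moreover $a=\mathcal O_{N+1}$, and for $0<\delta<r$,*
$$\sup_{A(r-\delta)}|a|+\sup_{B(r-\delta)}|b|\le M\delta^{-M}\sup_{E(r)}|q|.\tag{1.5}$$

**Proof.** Choose a smooth function $\chi$, equal to $0$ on $(A\setminus B)(r_*)$ and to $1$ on $(B\setminus A)(r_*)$. After extension by zero, $\chi q$ is smooth on $A(r)$, $(\chi-1)q$ is smooth on $B(r)$, and $q\bar\partial\chi$ is a smooth $\bar\partial$-closed form on $K(r)$.

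In the coordinates $(e^{i\theta},y,x,\xi)$, the set $K(r)$ is a bounded pseudoconvex domain. By Hörmander's theorem [Hö], on such a domain the equation $\bar\partial u=f$, with $f$ a $\bar\partial$-closed $(0,1)$-form, has a solution with $\|u\|_{L^2}\le C\|f\|_{L^2}$, where $C$ depends only on the diameter. Let $u$ be the solution of least norm for $f=q\bar\partial\chi$. Then $a=\chi q-u$ and $b=(\chi-1)q-u$ are holomorphic, and (1.5) follows from the mean value inequality.

If $(\theta,y,x,\xi)\in K(r-\delta)$, then $(\theta,0)\in A(r-\delta)$ by (1.4). So the Taylor polynomial of $a$ of degree $N$ in $(y,x,\xi)$ is holomorphic on all of $K(r)$, and by Cauchy's inequalities it satisfies an estimate of the form (1.5). We subtract it from both $a$ and $b$, and symmetrize. #

Now let $q_s$ be a continuous family of real holomorphic functions on $E(r)$, bounded by a small number $\varepsilon_0$, and let $\gamma_s$ be its flow. We shall split $\gamma_1$ by iteration. Put $\delta_\nu=2^{-\nu-5}r$, $r_0=r$ and $r_{\nu+1}=r_\nu-8\delta_\nu$, so that $r_\nu>r/2$.

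Start from $q^0_s=q_s$. Suppose that $|q^\nu_s|\le\varepsilon_\nu$ on $E(r_\nu)$, and write $q^\nu_s=a_s-b_s$ by the lemma. On the $(r_\nu-2\delta_\nu)$-neighborhoods of $E,A,B$ respectively, these three functions have gradients bounded by $d_\nu=C\delta_\nu^{-M-1}\varepsilon_\nu$. Assume that $d_\nu\le\delta_\nu$, and let $\gamma^\nu_s,\alpha^\nu_s,\beta^\nu_s$ be their flows. By (1.2), the family
$$\gamma^{\nu+1}_s=\beta^\nu_s\circ\gamma^\nu_s\circ(\alpha^\nu_s)^{-1}\tag{1.6}$$
has the logarithmic derivative
$$q^{\nu+1}_s=b_s+q^\nu_s\circ(\beta_s^\nu)^{-1}-a_s\circ\alpha^\nu_s\circ(\gamma^\nu_s)^{-1}\circ(\beta^\nu_s)^{-1},$$
which is defined on $E(r_{\nu+1})$. Since $b_s+q_s^\nu-a_s=0$, it is bounded there by
$$\varepsilon_{\nu+1}=4d_\nu^2\le C^{\nu+1}\varepsilon_\nu^2 ,$$
with $C$ depending on $r$. Thus $\varepsilon_\nu\le(C'\varepsilon_0)^{2^\nu}$. For small $\varepsilon_0$ we get $d_\nu\le\delta_\nu$ for all $\nu$, and $\sum d_\nu=\mathcal O(\varepsilon_0)$.

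The products $\alpha^\nu_1\circ\dots\circ\alpha^0_1$ and $\beta^\nu_1\circ\dots\circ\beta^0_1$ therefore converge uniformly on $A(r/4)$ and $B(r/4)$. By (1.6), on $E(r/8)$,
$$\gamma_1^{\nu+1}\circ\alpha^\nu_1\circ\dots\circ\alpha^0_1=\beta^\nu_1\circ\dots\circ\beta^0_1\circ\gamma_1,$$
and $\gamma_1^{\nu+1}\to\mathrm{id}$. In the limit we obtain

**Proposition 1.2.** *Assume (1.4) and fix $0<r\le r_*$. Let $\gamma_s$ be the flow of a continuous family of real holomorphic functions on $E(r)$, bounded by $\varepsilon_0$. If $\varepsilon_0$ is small enough, there are real holomorphic canonical transformations $\alpha$ on $A(r/4)$ and $\beta$ on $B(r/4)$, at uniform distance $\mathcal O(\varepsilon_0)$ from the identity, such that*
$$\alpha=\mathrm{id}+\mathcal O_N,\qquad\alpha=\beta\circ\gamma_1\ \text{ on }E(r/8).$$

Since they are close to the identity, $\alpha$ and $\beta$ are injective on $A(r/8)$ and $B(r/8)$, and the inverses are defined on $A(r/16)$ and $B(r/16)$.

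## 2. Insertion of a resonance.

Let $p_0$ and $\ell$ be real holomorphic functions near $K_{2R}$, with $\ell=0$ on $\Lambda$, and let $K=K_R$. In the applications $p_0$ is the normal form, and $\ell=0$ is a limit of resonant hypersurfaces. Our Hamiltonians will be conjugate to $p_0$ along the whole of this hypersurface, in the following sense.

**Definition 2.1.** Let $p$ be real and holomorphic near $K$. A *chart* for $p$ is a real injective holomorphic canonical transformation $\Theta:W\to X$, with $W\subset K_{3R/2}$ open, such that

(i) $p=p_0\circ\Theta$ on $W$, and $\sup_W|\Theta-\mathrm{id}|<R/10$;

(ii) $K\cap\Lambda\subset W$, $\Theta=\mathrm{id}+\mathcal O_3$ near $K\cap\Lambda$, and $K_{R/2}\cap\ell^{-1}(0)\subset\Theta(W)$;

(iii) for some $e>0$, the set $\{\rho\in W\cap K;\ |\ell(\Theta(\rho))|\le e\}$ is compact.

The identity on the interior of $K_{3R/2}$ is a chart for $p_0$.

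**Definition 2.2.** A *model* is a pair $(\ell_1,V)$ of real holomorphic functions, with $\ell_1$ defined near $K_{2R}$ and $V$ near $K_{2R}\cap\ell_1^{-1}(0)$, which has two properties. First, $\ell_1$ and $\ell$ have no common zero in $K_{2R}$. Second, for every sufficiently small $\mu>0$, the equation
$$H_{p_0+sV}\,q_s=V\tag{2.1}$$
has a solution which is holomorphic in $(s,\rho)$ near $\{0\}\times(K_{2R}\cap\{\mu\le|\ell_1|\le2\mu\})$.

After symmetrization, $q_s$ is real for real $s$. Let $\Psi_s$ be its flow, for small $s\ge0$. By (1.3), near the ring $K_{2R}\cap\{\mu\le|\ell_1|\le2\mu\}$ we have
$$(p_0+sV)\circ\Psi_s=p_0.\tag{2.2}$$

Let $\Theta$ be a chart for $p$, and let $(\ell_1,V)$ be a model with $|\ell_1-\ell|\le e/2$ on $K_{2R}$. The function $\ell_1\circ\Theta$ has no zero on the compact set
$$Z=\{\rho\in W\cap K;\ \ell(\Theta(\rho))=0\}\supset K\cap\Lambda .$$
Let $L$ be any compact set, invariant under conjugation, with $Z\subset L\subset W\cap K$ and $\ell_1\circ\Theta\neq0$ on $L$. Take $\mu<e/4$ so small that $|\ell_1\circ\Theta|>2\mu$ on $L$, and put
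$$A=K\setminus\{\rho\in W;\ |\ell_1\circ\Theta|<\mu\},\qquad B=\{\rho\in W\cap K;\ |\ell_1\circ\Theta|\le2\mu\}.\tag{2.3}$$
The set $A$ is compact, and so is $B$ by (iii). The closure of $B\setminus A$ lies in the open set $\{|\ell_1\circ\Theta|<2\mu\}$, which does not meet $A\setminus B$. Also $L\subset A$. Thus (1.4) holds.

For small $\epsilon>0$, the family $\gamma_s=\Theta^{-1}\circ\Psi_{\epsilon s}\circ\Theta$ has the logarithmic derivative $\epsilon q_{\epsilon s}\circ\Theta$. This is $\mathcal O(\epsilon)$ on a fixed neighborhood of $E=A\cap B$. Proposition 1.2 gives $\alpha,\beta$ with
$$\alpha\circ\Theta^{-1}=\beta\circ\Theta^{-1}\circ\Psi_\epsilon\quad\text{near }\Theta(E).\tag{2.4}$$
Define
$$\tilde p=p\circ\alpha^{-1}\ \text{ near }A,\qquad\tilde p=(p_0+\epsilon V)\circ\Theta\circ\beta^{-1}\ \text{ near }B.\tag{2.5}$$
By (2.2) and (2.4) the two expressions agree near $E$. So $\tilde p$ is real and holomorphic on a neighborhood of $K$ which is independent of $\epsilon$.

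Let $\tilde W=L(r')$, with $r'$ small and independent of $\epsilon$, and put $\tilde\Theta=\Theta\circ\alpha^{-1}$. When $\epsilon\to0$, $\tilde\Theta$ tends to $\Theta$ uniformly near the closure of $\tilde W$. Hence (i) holds for $\tilde p,\tilde\Theta$ when $\epsilon$ is small. So does (ii), because $\Theta^{-1}(K_{R/2}\cap\ell^{-1}(0))\subset Z$. Finally, $\ell\circ\Theta$ has no zero on the compact set $K\cap\partial\tilde W$. The same is then true of $\ell\circ\tilde\Theta$, which gives (iii) with a new $e$. This proves

**Proposition 2.3.** *Let $p,\Theta,(\ell_1,V),L,\mu$ be as above, and let $N\ge3$. For all sufficiently small $\epsilon>0$, (2.5) defines a real holomorphic function $\tilde p$ near $K$. It has the chart $\tilde\Theta=\Theta\circ\alpha^{-1}$ on a neighborhood of $L$, and*
$$\tilde p-p=\mathcal O_N,\qquad\tilde\Theta-\Theta=\mathcal O_N .$$
*When $\epsilon\to0$, we have $\tilde p\to p$, $\tilde\Theta\to\Theta$, $\alpha\to\mathrm{id}$ and $\beta\to\mathrm{id}$, uniformly on fixed neighborhoods of $K$, $L$, $A$ and $B$ respectively.*

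Suppose that there are models with $\ell_1$ arbitrarily close to $\ell$ on $K_{2R}$. Starting from $p^0=p_0$ and $\Theta^0=\mathrm{id}$, we can then apply the proposition repeatedly and obtain Hamiltonians $p^\nu$ with charts $\Theta^\nu$. Once $p^\nu$ is known, we are free to choose an integer $N_\nu>N_{\nu-1}$ and a number $0<\eta_\nu\le\eta_{\nu-1}/2$. We perform the next step with $N=N_\nu$ and with $\epsilon$ so small that $|p^{\nu+1}-p^\nu|\le\eta_\nu$ on $K$.

The limit $p=\lim p^\nu$ is real and holomorphic in the interior of $K$, and
$$\sup_K|p-p^\nu|\le2\eta_\nu,\qquad p-p^\nu=\mathcal O_{N_\nu}.\tag{2.6}$$
Each Taylor coefficient of $\Theta^\nu$ along $\Lambda$ is eventually independent of $\nu$. We get a formal canonical transformation $\hat\Theta=\mathrm{id}+\mathcal O_3$, with coefficients holomorphic for $|\operatorname{Im}\theta|<R$, such that
$$p=p_0\circ\hat\Theta\quad\text{as formal series along }\Lambda.\tag{2.7}$$

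## 3. Functions whose powers have mean value zero.

In section 4 the equation (2.1) will be solvable when all powers of a certain periodic function $v$ have mean value zero. At a resonance with negative action, the reality of $V$ will mean that
$$v(\bar\psi+\pi)=\overline{v(\psi)}.\tag{3.1}$$
No non-zero trigonometric polynomial has both properties. Indeed, by [DuKa] the first property forces all its frequencies to have the same sign, while (3.1) makes the set of frequencies symmetric. We shall see that there are nevertheless solutions in every strip $|\operatorname{Im}\psi|\le a$. The method is to fix the function and vary the measure, which is a linear problem.

Choose $\lambda>0$ with $5\lambda<e^{-a-2}$, and put $\iota(z)=-1/\bar z$. Let $\Gamma$ be the positively oriented circle with diameter $[-1/\lambda,\lambda]$, and let $\Delta$ be the closed disc with diameter $[2\lambda,4\lambda]$. Then $\iota(\Gamma)=\Gamma$. The disc $\Delta$ lies outside $\Gamma$ but inside the unit circle, while $\iota(\Delta)$ lies inside $\Gamma$.

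The complement of $\Gamma\cup\Delta\cup\iota(\Delta)$ in the Riemann sphere has two components, which contain $0$ and $\infty$ respectively. Let $g_0(z)=(z-3\lambda)/\lambda$ and $0<\delta<1/4$. By Runge's theorem there is a Laurent polynomial $g$ with
$$|g|\le\delta\text{ on }\Gamma,\qquad|g-g_0|\le\delta\text{ on }\Delta,\qquad|g-\overline{g_0\circ\iota}|\le\delta\text{ on }\iota(\Delta).$$
Replacing $g$ by $(g+\overline{g\circ\iota})/2$, we may assume that $g\circ\iota=\bar g$.

By Rouché's theorem, $g(\Delta)$ contains the closed disc with center $0$ and radius $1/2$. For every polynomial $\phi$ with $\phi(0)=0$, the Schwarz lemma then gives
$$\max_\Gamma|\phi\circ g|\le2\delta\max_\Delta|\phi\circ g|.\tag{3.2}$$
Let $f$ be continuous on $\Gamma$. By (3.2) and the Hahn–Banach theorem, there is a complex measure $m$ on $\Delta$ such that for all these $\phi$,
$$\int\phi\circ g\,dm=-\frac1{2\pi i}\int_\Gamma(\phi\circ g)f\,dz,\qquad\|m\|\le C\delta\max_\Gamma|f|.\tag{3.3}$$
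In this section the constants depend on $\lambda$ but not on $\delta$ or $g$.

Start with $f_0=1/z$. Given $f_k$, let $m_{k+1}$ be the measure in (3.3) and put $f_{k+1}(z)=\int(z-\zeta)^{-1}dm_{k+1}(\zeta)$. Then $\|m_k\|\le(C\delta)^k$. For small $\delta$ the sums $m=\sum_{k\ge1}m_k$ and $f=\sum_{k\ge0}f_k$ converge and satisfy the identity in (3.3), and
$$f(z)=\frac1z+\int\frac{dm(\zeta)}{z-\zeta},\qquad\|m\|=\mathcal O(\delta).$$
The cycle $\{|z|=1\}-\Gamma$ has winding number $0$ around the origin and $1$ around $\Delta$. The residue theorem and (3.3) give
$$\frac1{2\pi i}\int_{|z|=1}(\phi\circ g)f\,dz=\int\phi\circ g\,dm+\frac1{2\pi i}\int_\Gamma(\phi\circ g)f\,dz=0.\tag{3.4}$$

Put $G(\varphi)=g(e^{i\varphi})$ and $w(\varphi)=e^{i\varphi}f(e^{i\varphi})$. Then $G$ has the symmetry (3.1), and $w=1+\mathcal O(\delta)$ for $|\operatorname{Im}\varphi|\le a+2$. By (3.4),
$$\int_0^{2\pi}G^kw\,d\varphi=0,\qquad k\ge1.\tag{3.5}$$
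Because of the symmetry of $G$, (3.5) also holds with $\overline{w(\bar\varphi+\pi)}$ in place of $w(\varphi)$. Taking the average of the two, we may assume that $w$ satisfies (3.1). Its mean value is then real and close to $1$, and we divide $w$ by it.

Let $u$ be the periodic primitive of $w-1$ with mean value zero. It satisfies (3.1) and is $\mathcal O(\delta)$. So the map $\psi=\varphi+u(\varphi)$ commutes with $\varphi\mapsto\bar\varphi+\pi$, and for small $\delta$ it has a holomorphic inverse $\varphi(\psi)$ on $|\operatorname{Im}\psi|<a+1$. The function $v(\psi)=G(\varphi(\psi))$ is not identically zero. Since $d\psi=w\,d\varphi$, (3.5) and Cauchy's theorem yield

**Proposition 3.1.** *For every $a>0$ there is a $2\pi$-periodic function $v\not\equiv0$, holomorphic for $|\operatorname{Im}\psi|<a+1$, which satisfies (3.1) and*
$$\int_0^{2\pi}v(\psi)^k\,d\psi=0,\qquad k=1,2,\dots\tag{3.6}$$

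## 4. Area preserving maps.

Let $F(I)=\omega I+\dots$ be a convergent real power series with $\omega\notin\mathbf Q$ and $F''\not\equiv0$. We treat two cases together.

*Fixed point.* $Y=\mathbf C^2_{x,\xi}$ and $S=\{0\}$. Here $I=zw$, where $z=(\xi+ix)/\sqrt2$ and $w=(\xi-ix)/\sqrt2$.

*Circle.* $Y=(\mathbf C/2\pi\mathbf Z)_\theta\times\mathbf C_I$, and $S$ is the real circle $I=0$. In this case we also assume that $F''(0)=0$.

Let $X=(\mathbf C/2\pi\mathbf Z)_t\times\mathbf C_\tau\times Y$, and put
$$p_0=\tau+F(I),\qquad\ell=I^2.$$
Choose $R$ so that $p_0$ is holomorphic near $K_{2R}$. We first construct models with $\ell_1=(I-c)(I-\bar c)$, where $c\neq0$ is arbitrarily small and
$$F'(c)=j/m,\qquad j\in\mathbf Z,\ m\in\mathbf N,\ m\geq1.\tag{4.1}$$

In the fixed point case we take $c<0$ and $m$ odd. This is possible because $F'$ is not constant. Near $I=c$ we introduce symplectic coordinates $(\theta,I)$ by
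$$z=\sqrt{-I}\,e^{i\theta},\qquad w=-\sqrt{-I}\,e^{-i\theta}.$$
Complex conjugation is the map $(z,w)\mapsto(\bar w,\bar z)$, that is $(\theta,I)\mapsto(\bar\theta+\pi,\bar I)$. Since $m$ is odd, it takes
$$\psi=m\theta-jt$$
to $\bar\psi+\pi$ modulo $2\pi$. On the compact set $K_{2R}\cap\{I=c\}$ we have $|\operatorname{Im}\psi|<a$ for some $a$. With $v$ from Proposition 3.1, the function $V=v(\psi)$ is therefore real and holomorphic near this set.

In the circle case, $F'-\omega$ has a multiple zero at $0$. So $F'$ is real and non-constant along some non-real arc issuing from $0$, and we can take $c$ non-real in (4.1). With $\psi$ as above, put $V=v(\psi)$, where $v=e^{i\psi}$ near $I=c$ and $v=e^{-i\psi}$ near $I=\bar c$. Again $V$ is real and (3.6) holds.

Put $P(I)=F(I)-jI/m$ and $p_s=p_0+sV$. Then
$$H_{p_s}\psi=mP'(I),\qquad H_{p_s}\big(P(I)+sv(\psi)\big)=0.$$
For small $\mu$, the only zeros of $P'$ in $\{|\ell_1|\le2\mu\}$ are $c$ and $\bar c$. Near the ring $\mu\le|\ell_1|\le2\mu$ and for small $s$, the equation $P(u)=P(I)+sv(\psi)$ has a unique solution $u$ close to $I$, and $H_{p_s}u=0$. Solving the same equation for $I$, we get an expansion
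$$\frac1{P'(I)}=\sum_{k\ge0}a_k(u)\,(sv(\psi))^k,\qquad|a_k|\le C^{k+1}.$$
By (3.6), $v^k$ has a periodic primitive $v_k$ with $|v_k|\le C^k$. The function
$$q_s=\frac1m\sum_{k\ge0}s^ka_k(u)\,v_{k+1}(\psi)\tag{4.2}$$
is then single valued and holomorphic, and $H_{p_s}q_s=v(\psi)$. Hence $(\ell_1,V)$ is a model.

Since $q_s$ depends only on $(I,\psi)$, its flow preserves $t$ and $\tau+jI/m$. Together with (2.2) this gives
$$(P(I)+sV)\circ\Psi_s=P(I).\tag{4.3}$$

We next pass to return maps. There is $\delta_0>0$ such that if $p$ is uniformly close to $p_0$ on $K$, then the energy surface $p=0$ is a graph $\tau=-h(t,\zeta)$ over $|\operatorname{Im}t|<\delta_0$, $\zeta\in S(\delta_0)$, with $h$ close to $F(I)$. All our Hamiltonians will be that close to $p_0$. When parametrized by $t$, the trajectories on this surface are those of the time dependent Hamiltonian $h$. The return map $\kappa$ to $t=0$ is a real holomorphic canonical transformation on a fixed neighborhood of $S$, and it is close to $\kappa_0=\exp2\pi H_{F(I)}$.

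If $p$ has a chart $\Theta$, then $I\circ\Theta$ is constant along trajectories. So
$$J(\zeta)=I\circ\Theta\,(0,-h(0,\zeta),\zeta)\tag{4.4}$$
is a first integral of $\kappa$, holomorphic near $S$. The next lemma shows that inserting a resonance creates a singularity of this integral.

**Lemma 4.1.** *Let $\Theta$ be a chart for $p$, and let $0<\delta<\delta_0$. Apply Proposition 2.3 to the model above, choosing first $c$, then $\mu$ and then $\epsilon$ sufficiently small. Then the function $\tilde J$ associated with $\tilde p,\tilde\Theta$ has no holomorphic extension to $S(\delta)$.*

**Proof.** Suppose that it has one. Transporting it by the flow of $\tilde h$, we get a holomorphic function $G(t,\zeta)$ on $U=\{|t|<\delta',\ \zeta\in S(\delta')\}$, where $\delta'>0$ is independent of $c,\mu,\epsilon$. We regard $G$ as a function on $X$ which does not depend on $\tau$. It equals $I\circ\tilde\Theta$ on $\{\tilde p=0\}$, near the set where $t=\tau=0$ and $\zeta\in S$.

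Put $\sigma_s(\zeta)=(0,-F(I)-sV|_{t=0},\zeta)$. Since $\Theta$ is the identity on $K\cap\Lambda$, there is $\delta''>0$, independent of $c,\mu,\epsilon$, such that $\Theta^{-1}\circ\sigma_0$ maps $S(\delta'')$ into a compact subset of $U\cap\operatorname{int}K$. Let $Y_c$ be the set where $|I|\le2|c|$ and $|z|=|w|$ (fixed point), or $|I|\le2|c|$ and $\theta$ is real (circle). Choose $c$ so small that $Y_c\subset S(\delta'')$.

The function $G\circ\alpha\circ\Theta^{-1}\circ\sigma_0$ is holomorphic on $S(\delta'')\cap\{|\ell_1|>\mu\}$, and it equals $I$ near $S$. For small $\mu$ the set $Y_c\cap\{|\ell_1|>\mu\}$ is connected and contains $S$. So the equality holds on a neighborhood of this set which is independent of $\epsilon$.

Now consider
$$g=G\circ\beta\circ\Theta^{-1}\circ\sigma_\epsilon,$$
which is holomorphic near $Y_c\cap\{|\ell_1|\le2\mu\}$. Since $\Psi_\epsilon$ preserves $t$, (2.2) shows that $\Psi_\epsilon\circ\sigma_0=\sigma_\epsilon\circ\Psi'_\epsilon$ on the ring, with $\Psi'_\epsilon=\mathrm{id}+\mathcal O(\epsilon)$. By (2.4), $g\circ\Psi_\epsilon'=I$ near $Y_c\cap\{\mu<|\ell_1|<2\mu\}$.

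Let $D\subset\mathbf C$ be the component of $\{I;\ |\ell_1|<3\mu/2\}$ which contains $c$. Using (4.3), we find for real $\theta$ and $I\in\partial D$ that
$$g(\theta,I)=I+\mathcal O(\epsilon),\qquad P(g(\theta,I))=P(I)+\epsilon v(m\theta).\tag{4.5}$$
Both sides of the second relation are holomorphic in $I$, so it holds throughout $D$. By the first relation and Rouché's theorem, $g(\theta,I_1)=c$ for some $I_1\in D$. Differentiating the second relation at $I_1$ gives $P'(I_1)=P'(c)\,\partial_Ig=0$. Hence $I_1=c$, and the second relation now says that $v(m\theta)=0$. This holds for all real $\theta$, which contradicts $v\not\equiv0$. #

We now run the iteration at the end of section 2, with two additional requirements.

First, we include the set $K^{\mathbf R}$ of real points of $K$ in $L$ at each step. This is allowed because $\ell_1$ has no real zeros: on real points $I\ge0$ in the fixed point case, and $I$ is real in the circle case. Thus every $\Theta^\nu$ is defined near $K^{\mathbf R}$. We take $\epsilon$ so small that $\|\Theta^{\nu+1}-\Theta^\nu\|_{C^{\nu+1}(K^{\mathbf R})}\le\eta_\nu$. For small $\eta_0$, the $\Theta^\nu$ converge to a $C^\infty$ canonical diffeomorphism $\Theta$, and $p=p_0\circ\Theta$ on $K^{\mathbf R}$.

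Second, fix numbers $\delta_\nu<\delta_0/2$, $\nu\geq1$, tending to $0$. By Lemma 4.1 we arrange that the integral $J^\nu$ of $p^\nu$ does not extend to $S(\delta_\nu)$. Write $J^\nu=\sum_dJ^\nu_d$, with $J_d^\nu$ homogeneous of degree $d$ in $(x,\xi)$, respectively in $I$. There must be a degree $d_\nu\ge\nu$ for which
$$\sup_{S(2\delta_\nu)}|J^\nu_{d_\nu}|>1,\tag{4.6}$$
since otherwise the series would converge on $S(\delta_\nu)$. We choose $N_\nu>d_\nu$, so that the later steps do not change this term.

Let $\kappa$ be the return map of the limit $p$, and define $J$ by (4.4). Its Taylor series $\hat J$ at $S$ contains all the terms in (4.6). So $\hat J$ converges on no complex neighborhood of $S$. We arrive at our first main result.

**Theorem 4.2.** *Let $F(I)=\omega I+\dots$ be a convergent real power series with $\omega$ irrational and $F''\not\equiv0$. Let $S$ be the origin of $\mathbf R^2$, or, if $F''(0)=0$, the circle $I=0$ in the cylinder. Then, on a fixed complex neighborhood of $S$, there are real holomorphic canonical transformations $\kappa$, arbitrarily close to $\kappa_0=\exp2\pi H_{F(I)}$ and tangent to it at $S$ to any prescribed finite order, with the following properties.*

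*a) Near $S$, $\kappa$ is conjugate to $\kappa_0$ by a $C^\infty$ canonical transformation tangent to the identity. In particular the Birkhoff normal form of $\kappa$ is $F$.*

*b) Every formal canonical transformation which conjugates $\kappa$ to $\kappa_0$ diverges.*

*c) Every real analytic first integral of $\kappa$ near $S$ is constant.*

**Completion of the proof.** Closeness and tangency follow from (2.6), by the choice of $\eta_0$ and $N_0$. The map $\Theta$ takes the section $\{t=0,\ p=0\}$ to a transversal section in $\{p_0=0\}$. We compose it with the projection to $t=0$ along the trajectories of $p_0$. This gives a $C^\infty$ canonical transformation $\Xi$, tangent to the identity at $S$, with $\Xi\circ\kappa=\kappa_0\circ\Xi$ and $I\circ\Xi=J$. This proves a).

Composition with $\kappa_0$ multiplies the $k$-th angular harmonic of a formal series by $e^{2\pi ikF'(I)}$. Since $\omega$ is irrational, the formal first integrals of $\kappa_0$ are the series in $I$. Those of $\kappa$ are therefore the series $\phi(\hat J)$. If such an integral vanishes on $S$ and has a $2\pi$-periodic Hamilton flow, then $e^{2\pi i\phi'}=1$, so it is an integer multiple of $\hat J$. If $\Xi'$ is any formal normalizing transformation, this applies to $I\circ\Xi'$, which is not zero. Hence $\Xi'$ diverges, and b) follows.

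For c) in the fixed point case we use Ito's theorem [It]. It says that a holomorphic symplectic map of $\mathbf C^{2d}$ with a non-resonant fixed point and $d$ functionally independent holomorphic first integrals has a convergent normalizing transformation. For $d=1$, a non-constant integral would thus contradict b).

In the circle case, a non-constant real analytic integral has the Taylor series $\phi(\hat J)$. So it is of the form $G_0+a I^k(1+\mathcal O(I))$, with constants $G_0$ and $a\ne0$. Extracting a $k$-th root, we get an analytic integral $I+\mathcal O(I^2)$. The associated action variable is an analytic integral which vanishes on $S$ and has a $2\pi$-periodic flow. Its Taylor series is a non-zero multiple of $\hat J$, which is impossible. #

*Remark.* At the fixed point, the formal logarithms of $\kappa$ given by [IaSj], Theorem 1.3, are the series $2\pi(F(\hat J)+k\hat J)$, $k\in\mathbf Z$. Since $\omega+k\ne0$, the function $F(I)+kI$ has an analytic inverse. So all these logarithms diverge, even though $\kappa=\exp2\pi H_{F(J)}$ exactly, with $J\in C^\infty$.

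*Remark.* Let $1,\omega_1,\dots,\omega_d$ be rationally independent. Take the product of the map for $F=\omega_1I+I^2$ with the maps $\exp2\pi H_{\omega_jI+I^2}$, $2\le j\le d$. This gives an elliptic fixed point in $\mathbf R^{2d}$ with the strictly convex normal form $\omega\cdot I+|I|^2$. The formal actions are unique as in the proof of b), and the first of them is $\hat J$. Hence there is no convergent normalization.

## 5. Invariant tori with indefinite torsion.

Let $n\ge3$ and $X=(\mathbf C/2\pi\mathbf Z)^n_\theta\times\mathbf C^n_I$. Let $\omega\in\mathbf R^n$ have rationally independent components, and let $Q$ be an invertible symmetric matrix with rational entries. We assume that
$$Qk\cdot k=0\ \text{ for some }k\in\mathbf Q^n\setminus\{0\},\tag{5.1}$$
$$k\mapsto Qk\cdot k\ \text{ takes both signs on }\omega^\perp.\tag{5.2}$$

Such a matrix exists for every $\omega$. Number the coordinates so that $|\omega_n|$ is smallest, write $\omega=(\omega',\omega_n)$, and take $Q=\operatorname{diag}(1,\dots,1,-1)$. On $\omega^\perp$, this form is positive on the subspace $k_n=0$, which has dimension $n-2$, and negative at $(-\omega_n\omega'/|\omega'|^2,1)$. In this example the restriction of $Q$ to $\omega^\perp$ is also non-degenerate.

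Let $p_0=\omega\cdot I+\frac12QI\cdot I$, and let $\mathcal C\subset\mathbf R^n\setminus\{0\}$ be the cone $Qk\cdot k=0$. We recall why its rational points are dense. If $k_0\in\mathcal C$ is rational, the map
$$k\mapsto(Qk\cdot k)k_0-2(Qk_0\cdot k)k$$
has rational coefficients and takes $\mathbf R^n$ into $\mathcal C\cup\{0\}$. It sends each $k\in\mathcal C$ with $Qk_0\cdot k\ne0$ to a non-zero multiple of $k$, and these $k$ are dense in $\mathcal C$ since $n\ge3$.

By (5.2), $\omega^\perp$ contains a plane on which $Q$ has signature $(1,1)$. Take $k_*\in\mathcal C$ in this plane. Then $Qk_*$ is not parallel to $\omega$, so the tangent space $(Qk_*)^\perp$ of $\mathcal C$ at $k_*$ is not contained in $\omega^\perp$. It follows that there are $c_0>0$ and rational points $k\in\mathcal C$, arbitrarily close to $k_*$, with
$$|(k-k_*)\cdot\omega|>c_0|k-k_*|.\tag{5.3}$$
Fix $R>0$ with $2R\|Q\|\le c_0$. For such a $k$, choose a positive integer $m$ with $mk\in\mathbf Z^n$, and put
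$$\ell=k_*\cdot(\omega+QI),\qquad\ell_1=k\cdot(\omega+QI),\qquad V=\cos(mk\cdot\theta).$$

The function $\ell$ vanishes for $I=0$. By (5.3), $\ell_1-\ell$ has no zero in $K_{2R}$. We have $H_{p_0}(k\cdot\theta)=\ell_1$. The field $H_V=m\sin(mk\cdot\theta)\,k\cdot\partial_I$ annihilates both $k\cdot\theta$ and $\ell_1$, because $Qk\cdot k=0$. Therefore
$$q_s=\frac{\sin(mk\cdot\theta)}{m\,\ell_1}$$
solves (2.1), and $(\ell_1,V)$ is a model. Moreover $\ell_1\to\ell$ when $k\to k_*$.

Let $I_0$ be the real point of the hyperplane $\ell_1=0$ which is nearest to the origin. Then $|I_0|=|k\cdot\omega|/|Qk|$ tends to $0$ when $k\to k_*$. Choose a real $\theta_0$ with $mk\cdot\theta_0=\pi/2$. Along the trajectory of $p_0+\epsilon V$ through $(\theta_0,I_0)$, both $\ell_1$ and $k\cdot\theta$ are constant, and
$$I(t)=I_0+\epsilon mtk.\tag{5.4}$$
We follow this trajectory until $|I|=R/2$. The resulting segment lies in $K_{R/2}\cap\ell_1^{-1}(0)$.

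Consider now the step from $p^{\nu-1}$, with chart $\Theta$, to $p^\nu$, taking $L=Z$. By (ii) in Definition 2.1 and compactness, $K_{R/2}\cap\ell_1^{-1}(0)\subset\Theta(W)$ when $k$ is close to $k_*$. By (i), the inverse image of this set lies in $K$, and hence in the set $B$ of (2.3). By (2.5), the image of our segment under $\beta\circ\Theta^{-1}$ is a real trajectory of $p^\nu$.

Recall that $\Theta$ is the identity for $I=0$ and moves points by less than $R/10$. We take first $k$ close to $k_*$ and then $\epsilon$ small. The trajectory of $p^\nu$ then starts in $|I|<1/\nu$, ends in $|I|>R/3$, and stays in $|I|<3R/4$.

This happens in a finite time. So we can choose $\eta_\nu$ so small that every real holomorphic Hamiltonian within $2\eta_\nu$ of $p^\nu$ on $K$ has a trajectory with the same three properties. By (2.6) this applies to the limit $p$, for every $\nu$. Together with (2.7), this proves our second main result.

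**Theorem 5.1.** *Let $n\ge3$, let $\omega\in\mathbf R^n$ have rationally independent components, and let $Q$ be an invertible symmetric rational matrix satisfying (5.1) and (5.2). Put $p_0=\omega\cdot I+\frac12QI\cdot I$. Then there are $R>0$ and real holomorphic Hamiltonians $p=p_0+\mathcal O(|I|^3)$ on $\{|\operatorname{Im}\theta|^2+|I|^2<R^2\}$, arbitrarily close to $p_0$, with the following properties.*

*a) The Birkhoff normal form of $p$ at the torus $I=0$ exists and is equal to $p_0$.*

*b) Every neighborhood of this torus contains the initial point of a real trajectory of $p$ which reaches $|I|>R/3$.*

For $p_0$ the torus has a basis of invariant neighborhoods, and by b) this fails for $p$. Hence no homeomorphism preserving the torus conjugates the two flows near it. In particular every normalizing transformation of $p$ diverges, although the frequency map $I\mapsto\omega+QI$ of its normal form is a diffeomorphism.

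## References.

[AnKa] D.V. Anosov, A.B. Katok, *New examples in smooth ergodic theory. Ergodic diffeomorphisms,* Trans. Moscow Math. Soc., 23(1970), 1–35.

[Be] P. Berger, *Analytic pseudo-rotations,* Ann. of Math., 199(2024).

[Br] A.D. Bruno, *Analytical form of differential equations I, II,* Trans. Moscow Math. Soc., 25(1971) and 26(1972).

[DuKa] J.J. Duistermaat, W. van der Kallen, *Constant terms in powers of a Laurent polynomial,* Indag. Math., 9(1998), 221–231.

[FaFa] G. Farré, B. Fayad, *Instabilities of invariant quasi-periodic tori,* J. Eur. Math. Soc., 24(2022).

[Fo] F. Forstnerič, *Noncritical holomorphic functions on Stein manifolds,* Acta Math., 191(2003), 143–189.

[Hö] L. Hörmander, *$L^2$ estimates and existence theorems for the $\bar\partial$ operator,* Acta Math., 113(1965), 89–152.

[IaSj] A. Iantchenko, J. Sjöstrand, *Birkhoff normal forms for Fourier integral operators II,* Amer. J. Math., 124(2002), 817–850.

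[It] H. Ito, *Convergence of Birkhoff normal forms for integrable systems,* Comment. Math. Helv., 64(1989), 412–461.

[Kr] R. Krikorian, *On the divergence of Birkhoff normal forms,* Publ. Math. IHÉS, 135(2022), 1–181; arXiv:1906.01096.

[LlSa] R. de la Llave, M. Saprykina, *Convergence of the Birkhoff normal form sometimes implies convergence of a normalizing transformation,* arXiv:2103.13535.

[Ne] N.N. Nekhoroshev, *An exponential estimate of the time of stability of nearly integrable Hamiltonian systems,* Russian Math. Surveys, 32(6)(1977), 1–65.

[Pe] R. Pérez-Marco, *Convergence or generic divergence of the Birkhoff normal form,* Ann. of Math., 157(2003), 557–574.

[Rü1] H. Rüssmann, *Über die Normalform analytischer Hamiltonscher Differentialgleichungen in der Nähe einer Gleichgewichtslösung,* Math. Ann., 169(1967), 55–72.

[Rü2] H. Rüssmann, *Stability of elliptic fixed points of analytic area-preserving mappings under the Bruno condition,* Ergodic Theory Dynam. Systems, 22(2002), 1551–1573.

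[Si] C.L. Siegel, *Über die Existenz einer Normalform analytischer Hamiltonscher Differentialgleichungen in der Nähe einer Gleichgewichtslösung,* Math. Ann., 128(1954), 144–170.

[Zu] N.T. Zung, *Convergence versus integrability in Birkhoff normal form,* Ann. of Math., 161(2005), 141–156.
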